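\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\ball}{\mathrm{B}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Min}{\mathsf{Minimization}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\poly}{poly}

\title{Convex Functions on Curved Spaces:\\ Charts, Cuts and Complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The ellipsoid method minimizes a convex function on $\IR^d$ up to error $2^{-n}$
in time polynomial in $d$ and $n$. Criscitiello, Mart\'inez-Rubio and Boumal
(2023) asked for a counterpart on Riemannian manifolds and gave one for constant
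curvature. For variable curvature, even on positive definite matrices, the
known running times for general geodesically convex functions are exponential
in $n$.
In this paper we remove the exponential dependence on every Hadamard manifold
whose curvature is bounded below. Using a scale-by-scale search loosely inspired by
R\"osnick-Neugebauer (2018), we obtain deterministic algorithms with running
time $(dn)^{\bigO(\log n)}$ in general, and polynomial in $n$ in each fixed
dimension. Approximate function values suffice as input. A bound polynomial in
$d$ and $n$ simultaneously remains open.
\end{abstract}

\section{Introduction}

Many optimization problems become convex once straight lines are replaced by
geodesics. Operator and tensor scaling are prominent examples
\cite{AGLOW18,BFG19}, and so are means and medians of covariance matrices. They
are posed on positive definite matrices or on products of such spaces, which
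have non-positive but non-constant curvature.

In Euclidean space, convexity alone yields an algorithm whose running time is
polynomial in the dimension $d$ and the number $n$ of correct digits
\cite{GLS88}. Criscitiello, Mart\'inez-Rubio and Boumal \cite{CMB23} posed the
Riemannian analogue as an open problem, and obtained such a bound for constant
curvature. The obstacle in the general case is that a subgradient confines the
minimizer to a \emph{curved} halfspace. Replacing it by a flat one is harmless
only until the ellipsoid becomes as thin as the error thus committed. From then
on the minimizer may be cut off.

Our use of scales is loosely inspired by R\"osnick-Neugebauer's study of operators on closed sets
\cite{Ros18}. There a bi-Lipschitz map is inverted by descending through a
sequence of scales, with a volume argument bounding the work at each of them
\cite[\S5.2]{Ros18}. Moreover, the ellipsoid method is alternated with polarity,
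so that the solution of one optimization problem supplies the halfspace for the
next \cite[\S3.3]{Ros18}. Our recursion resembles both. The bi-Lipschitz map here is the
exponential map, which on a ball of radius $w$ changes squared distances by at
most $2w^4$. Minimizing over a ball of radius $2w^2$ produces a halfspace with
enough slack to absorb this error. The radius is thus \emph{squared} from one
scale to the next, and only $\log_2 n+\bigO(1)$ scales occur.

\subsection*{Results obtained in this paper}

Let $M$ be a Hadamard manifold of dimension $d$ with curvature in $[-1,0]$. We
minimize a convex $1$-Lipschitz function over a ball of radius $R$ up to error
$\varepsilon$, and write $n=\lceil\log_2((R+1)/\varepsilon)\rceil$.
Section~\ref{sec:model} fixes the model. We then give deterministic algorithms
using
\begin{itemize}
\item $(R+1)\,(dn)^{\bigO(\log n)}$ operations in general
  (Theorem~\ref{thm:quasi}), and
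\item $\bigO((R+1)\,n^{d+2})$ operations for each fixed $d$
  (Theorem~\ref{thm:fixed}).
\end{itemize}
The bounds are uniform in $M$; in particular, no derivative of the curvature
enters. Up to a factor $\poly(d,n)$ they persist if only approximate function
values are available (Theorem~\ref{thm:values}). To our knowledge these are the
first running times subexponential in $n$ for this class of manifolds and
functions.

The second result settles, for these manifolds, whether convex minimization is
polynomial-time in the precision when the dimension is fixed. The problem of
\cite{CMB23} asks for more: $\poly(d)\cdot n$ queries with $\poly(d)$ operations
each, and positive curvature is admitted. \emph{We do not reach that bound.} The
first result comes within a factor $\bigO(\log n)$ in the exponent of
polynomial time.

\subsection*{Preliminaries, nomenclature}

Throughout, $M$ is a complete, simply connected Riemannian manifold of dimension
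$d\ge2$ with sectional curvature in $[-1,0]$. Any finite lower curvature bound
can be brought to this form by rescaling. Closed balls are denoted by
$\ball(c,w)$. The map $\exp_c\colon T_cM\to M$ is a diffeomorphism with inverse
$\log_c$. When the center $c$ is understood we identify $T_cM$ with $\IR^d$ and
write $\hat z=\log_c z$. By $\Gamma_v$ we denote parallel transport from $c$ to
$\exp_c v$ along the geodesic.

A function $F\colon M\to\IR$ is \emph{convex} if it is convex along every
geodesic. A \emph{subgradient} at $x$ is a $g\in T_xM$ with
$F(z)\ge F(x)+\ip{g}{\log_x z}$ for all $z$. We call $F$ \emph{$L$-Lipschitz on}
a ball $B$ if its subgradients at points of $B$ have norm at most $L$. A
\emph{$\delta$-minimizer of $F$ on $B$} is an $x\in B$ with
$F(x)\le\min_BF+\delta$.

\begin{fact}[comparison geometry; \cite{BH99,CE75,BK81}]\label{fact:comp}\
\begin{enumerate}
\item The distance is convex on $M\times M$. If $y_s$ is the point at fraction
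  $s$ of the geodesic from $y$ to $z$, then for all $x$
  \[
    \dist(x,y_s)^2\le(1-s)\dist(x,y)^2+s\dist(x,z)^2-s(1-s)\dist(y,z)^2 .
  \]
\item The map $\log_c$ is $1$-Lipschitz. For $r\le1$ and $y,z\in\ball(c,r)$,
  \[
    \dist(y,z)^2\le(1+r^2/2)\,|\hat y-\hat z|^2\le|\hat y-\hat z|^2+2r^4 .
  \]
\item The function $\frac12\dist(\cdot,q)^2$ has gradient $-\log_yq$ at $y$.
  On $\ball(q,1)$ its Hessian is at most $2$.
\item There is an absolute constant $C_1$ such that for $r\le1$ and
  $y,z\in\ball(c,r)$,
  \[
    \bigl|\Gamma_{\hat y}^{-1}\log_yz-(\hat z-\hat y)\bigr|
    \le C_1r^2\,|\hat z-\hat y| .
  \]
\end{enumerate}
\end{fact}

Item (2) is Rauch's theorem together with $(\sinh r/r)^2\le1+r^2/2$. For (4),
cf.\ \cite[App.~C]{Kar77}, let $\gamma$ be the geodesic from $y$ to $z$ and put
$\xi=\Gamma_{\hat y}^{-1}\gamma'(0)$. The curvature tensor is bounded by an
absolute constant. So the holonomy of the triangle $c,y,\gamma(s)$ is within
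$\bigO(r^2)$ of the identity, and by the Jacobi equation $D\exp_c(v)$ is within
$\bigO(r^2)$ of $\Gamma_v$ for $|v|\le r$. Hence
$(\log_c\circ\gamma)'(s)=\xi+\bigO(r^2)|\xi|$, and integration gives the claim.

\section{Model, oracles and complexity}\label{sec:model}

\subsection{Computational model}

We count \emph{operations} on real numbers. These are arithmetic, square roots,
comparisons, oracle calls, and the primitives of $M$: evaluating $\exp$, $\log$,
inner products or parallel transport, and choosing an orthonormal basis of a
tangent space.

\begin{defi}[oracles]
A \emph{value oracle} for $F$ returns, given $x\in M$ and $\eta>0$, a number
within $\eta$ of $F(x)$. A \emph{first-order oracle} in addition returns a
tangent vector within $\eta$ of some subgradient at $x$.
\end{defi}

\begin{defi}[{$\Min$}]
An instance consists of an oracle for a convex $1$-Lipschitz $f\colon M\to\IR$,
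a ball $B_0=\ball(x_0,R)$, and $0<\varepsilon\le1/4$. A solution is an
$\varepsilon$-minimizer of $f$ on $B_0$. The \emph{precision parameter} is
$n=\lceil\log_2((R+1)/\varepsilon)\rceil$.
\end{defi}

\emph{Convention.} Oracles are first-order until Section~\ref{sec:values}. All
implied constants are absolute unless $d$ is said to be fixed.

\subsubsection*{A few historical remarks.}

The Riemannian subgradient method has complexity of order $\varepsilon^{-2}$
\cite{ZS16}. Rusciano \cite{Rus20} showed by a centerpoint theorem that a number
of \emph{queries} logarithmic in $1/\varepsilon$ suffices on Hadamard manifolds,
but without an efficient way of finding the query points. The algorithm of
\cite{CMB23} for constant curvature makes $\bigO(d^2\log^2(1/\varepsilon))$
queries for bounded $R$. It relies on charts in which all geodesics are
straight, and these exist only for constant curvature. Second-order and
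interior-point methods \cite{AGLOW18,BFG19,HNW23} reach high precision under
further hypotheses on the function, such as self-concordance. A polynomial
dependence on $R$ is to be expected from the lower bounds in \cite{CB22}.

Minimization over a small ball was studied as an oracle in \cite{CJJ20}, and the
reduction in Lemma~\ref{lem:small} is used in \cite{CMB23}. The exact Euclidean
case of inequality \eqref{eq:pyth} below appears in \cite{GLRR25}. Separating by
means of an inexact proximal point goes back to \cite{SS99}. The bisection in
Section~\ref{sec:fixed} is related to the trapping methods of \cite{BM20}.

\subsection{Common proof arguments}

\subsubsection*{Exact penalties.}

Let $F$ be convex and $L$-Lipschitz on $M$, let $B$ be a ball, and let $\pi_B$
be the radial projection onto $B$. The function
\[
  F^B=F+L\dist(\cdot,B)
\]
is convex and $2L$-Lipschitz. It agrees with $F$ on $B$ and satisfies
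$F(\pi_By)\le F^B(y)$. An oracle for $F$ yields one for $F^B$ with $\bigO(d)$
additional operations per call. We write $F_0=f^{B_0}$.

\subsubsection*{Restriction to small balls.}

\begin{lem}\label{lem:small}
Let $0<w\le1$ and $\delta=w\varepsilon/(4R+2)$. Then $\Min$ reduces to
$\bigO((R+1)n/w)$ computations of a $\delta$-minimizer of $F_0$ on a ball of
radius $w$.
\end{lem}

\begin{proof}
Let $x^*$ minimize $f$ on $B_0$ and put $t=w/(2R+1)$. Given $x_k\in B_0$, let
$x_{k+1}$ be the projection to $B_0$ of a $\delta$-minimizer of $F_0$ on
$\ball(x_k,w)$. This ball contains the point at fraction $t$ from $x_k$ to
$x^*$. So $e_k=f(x_k)-f(x^*)$ satisfies $e_{k+1}\le(1-t)e_k+\delta$. Since
$e_0\le R$ and $\delta/t=\varepsilon/2$, the claim follows.
\end{proof}

\subsubsection*{Volume argument.}

Let $F$ be convex and $L$-Lipschitz on $B=\ball(c,w)$, with $w\le1/4$ and
$0<\delta\le Lw$. Put
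\[
  F^*=\min_BF,\qquad Z=\{z\in B\mid F(z)\le F^*+\delta/4\}.
\]
A \emph{cut at} $v\in T_cM$, $|v|\le w$, is a pair $(x,a)\in B\times T_cM$ such
that
\begin{equation}\label{eq:cut}
  F(x)\le F^*+3\delta/4
  \qquad\text{or}\qquad
  \ip{a}{\hat z-v}<0\ \text{ for all } z\in Z .
\end{equation}
We need not know which alternative holds.

\begin{lem}\label{lem:ell}
A $\delta$-minimizer of $F$ on $B$ can be found from
$\bigO(d^2\log(2Lw/\delta))$ cuts. Each is accompanied by one evaluation of $F$
to precision $\delta/8$ and $\bigO(d^2)$ further operations.
\end{lem}

\begin{proof}
Run the central-cut ellipsoid method \cite[Ch.~3]{GLS88} in $T_cM$, starting
with the ball $\log_cB$. At a center $v$ with $|v|>w$ cut with normal $v$.
Otherwise obtain a cut $(x,a)$, record $x$, and cut with normal $a$; stop if
$a=0$. Each step multiplies the volume by at most $e^{-1/(2d+2)}$.

As long as the first alternative of \eqref{eq:cut} has never held, we have
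$a\ne0$ and the ellipsoid contains $\log_cZ$. Let $z^*$ minimize $F$ on $B$ and
put $t=\delta/(16Lw)$. By Fact~\ref{fact:comp}(2), $\log_cZ$ contains the copy
of $\log_cB$ contracted by the factor $t$ towards $\hat z^*$. Hence after more
than $2d(d+1)\ln(1/t)$ steps some recorded point has value at most
$F^*+3\delta/4$. Return the recorded point of least approximate value.
\end{proof}

\subsubsection*{Envelopes.}

For $F$ convex and $L$-Lipschitz on $M$ and $0<\lambda\le1/(2L)$ put
\[
  H_y(q)=F(q)+\frac{\dist(y,q)^2}{2\lambda},\qquad h(y)=\min_qH_y(q).
\]
This is the Moreau envelope. We recall the properties needed later.

\begin{lem}\label{lem:env}
The function $H_y$ has a unique minimizer $q_y$. Put
$g_y=-\lambda^{-1}\log_yq_y$.
\begin{enumerate}
\item $|g_y|\le L$, and $H_y(q)\ge h(y)+\dist(q,q_y)^2/(2\lambda)$ for all $q$.
\item $h$ is convex and $L$-Lipschitz, $F-\lambda L^2/2\le h\le F$, and
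  $\inf h=\inf F$.
\item $g_y$ is a subgradient of $h$ at $y$, and for $\dist(y,z)\le1/2$,
  \[
    0\le h(z)-h(y)-\ip{g_y}{\log_yz}\le\dist(y,z)^2/\lambda .
  \]
\end{enumerate}
\end{lem}

\begin{proof}
By Fact~\ref{fact:comp}(1), $H_y$ is $\lambda^{-1}$-strongly convex. This gives
$q_y$ and the inequality in (1). Moving $q_y$ towards $y$ would decrease $H_y$
if $|g_y|>L$. Since $H_y(q)$ is convex in $(y,q)$, the function $h$ is convex.
The upper bound in (3) follows from $h(z)\le H_z(q_y)$ and
Fact~\ref{fact:comp}(3). Applied in opposite directions, it forces the convex
function $h$ to have gradient $g_y$ at $y$. This proves the rest of (3) and the
Lipschitz bound. The other claims in (2) follow from
$F(q)\ge F(y)-L\dist(y,q)$ and $\inf F\le h\le F$.
\end{proof}

\section{Comparing balls of different radii}\label{sec:quasi}

\begin{thm}[complexity of $\Min$]\label{thm:quasi}
$\Min$ is solvable deterministically with
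\[
  (R+1)\cdot\bigl(\bigO(d^2n)\bigr)^{\log_2n+\bigO(1)}
  =(R+1)\,(dn)^{\bigO(\log n)}
\]
operations. The oracle is only asked for precision $2^{-\bigO(n)}$.
\end{thm}

The proof uses two sources of cuts. If the ball is so small that curvature is
invisible at the requested accuracy, a subgradient will do. Otherwise we
minimize over a much smaller ball around the center of the ellipsoid, and cut
perpendicularly to the resulting displacement. In the next two lemmas
$B=\ball(c,w)$, $F$, $L$ and $\delta$ are as in \eqref{eq:cut}.

\begin{lem}[cuts from subgradients]\label{lem:base}
If $\delta\ge128Lw^3$, then a cut at any $v$ can be computed from one oracle
call of precision $\delta/8$.
\end{lem}

\begin{lem}[cuts from smaller balls]\label{lem:step}
Let $F$ be $L$-Lipschitz on $M$, let $|v|\le w$, and let $y$ be a
$(w^2\delta/16)$-minimizer of $F^B$ on $\ball(\exp_cv,2w^2)$. Then
$(\pi_By,\;v-\hat y)$ is a cut at $v$.
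\end{lem}

The smaller problem has to be solved more accurately than the original one. The
recursion terminates nonetheless, because the curvature error shrinks faster
than the required accuracy.

\begin{proof}[Proof of Theorem~\ref{thm:quasi}]
By Lemma~\ref{lem:small} it suffices to find $\delta_0$-minimizers of $F_0$ on
balls of radius $w_0=1/4$, where $2^{-n-4}\le\delta_0\le1/2$. Put $L_0=2$ and
\[
  w_{j+1}=2w_j^2,\qquad L_{j+1}=2L_j,\qquad\delta_{j+1}=w_j^2\delta_j/16 .
\]
Then $w_j=2^{-2^j-1}$, and $\delta_j\le L_jw_j$ by induction.

A \emph{task of level $j$} asks for a $\delta_j$-minimizer of a convex
$L_j$-Lipschitz function on a ball of radius $w_j$. We solve it by
Lemma~\ref{lem:ell}. If $\theta_j=\delta_j/(L_jw_j^3)$ is at least $128$, the
cuts come from Lemma~\ref{lem:base}. Otherwise they come from
Lemma~\ref{lem:step}, at the price of one task of level $j+1$ each.

\emph{Correctness:} It only remains to see that the recursion ends. We have
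$\theta_{j+1}=\theta_j/(256w_j)$ and $\theta_0\ge2^{-n}$, hence
\[
  \theta_j=\theta_0\,2^{2^j-1-7j}\ge2^{2^j-1-7j-n}.
\]
For $J=\lceil\log_2n\rceil+6$ this gives $\theta_J\ge128$. So no level exceeds
$J$.

\emph{Complexity:} For $j\le J$ the numbers $1/w_j$, $L_j$ and $1/\theta_j$ are
at most $2^{\bigO(n)}$, and therefore so is $1/\delta_j$. Thus every task uses
$\bigO(d^2n)$ cuts. The function of a task of level $j$ is $f$ plus $j+1$
penalty terms, so it is evaluated with one oracle call and $\bigO((j+1)d)$
operations. Multiplying over at most $J+1$ levels, and by the $\bigO((R+1)n)$
rounds of Lemma~\ref{lem:small}, gives the bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Let $x=\exp_cv$ and let $g$ be the vector returned at $x$, so that $|g|\le2L$.
Put $p=\exp_x(wg/(2L))\in\ball(c,2w)$. We claim that $(x,\hat p-v)$ is a cut.

Suppose $F(x)>F^*+3\delta/4$ and let $z\in Z$. Then $F(z)-F(x)<-\delta/2$. Since
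$\dist(x,z)\le1/2$, the subgradient inequality gives
$\ip{g}{\log_xz}<-\delta/4$. As $\log_x$ is $1$-Lipschitz,
\[
  \dist(p,z)^2\ge|\log_xp-\log_xz|^2
  >\dist(x,p)^2+\dist(x,z)^2+\frac{w\delta}{4L}.
\]
Fact~\ref{fact:comp}(2) with $r=2w$ now yields
\[
  2\ip{\hat p-v}{\hat z-v}
  =|\hat p-v|^2+|\hat z-v|^2-|\hat p-\hat z|^2
  <32w^4-\frac{w\delta}{4L}\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Write $x=\exp_cv$, $u=2w^2$ and $s=w^2/8$. Suppose that
$F(\pi_By)>F^*+3\delta/4$ and let $z\in Z$. Then
$F^B(z)=F(z)<F^B(y)-\delta/2$. The point $y_s$ at fraction $s$ from $y$ to $z$
therefore satisfies
\[
  F^B(y_s)<F^B(y)-s\delta/2=F^B(y)-w^2\delta/16\le\min_{\ball(x,u)}F^B .
\]
So $y_s$ lies outside $\ball(x,u)$, whereas $y$ lies inside. By
Fact~\ref{fact:comp}(1),
\[
  u^2<(1-s)u^2+s\dist(x,z)^2-s(1-s)\dist(y,z)^2,
\]
that is,
\begin{equation}\label{eq:pyth}
  \dist(x,z)^2>u^2+(1-s)\dist(y,z)^2 .
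\end{equation}
We transfer this inequality to the chart at $c$. Fact~\ref{fact:comp}(2) gives
$|\hat z-\hat y|\le\dist(y,z)\le3w$ and $|\hat z-v|^2\ge\dist(x,z)^2-2w^4$.
Hence
\begin{align*}
  2\ip{v-\hat y}{\hat z-v}
  &=|\hat z-\hat y|^2-|\hat z-v|^2-|v-\hat y|^2\\
  &<s\dist(y,z)^2-u^2+2w^4
  \le\bigl(\tfrac98-4+2\bigr)w^4<0 .\qedhere
\end{align*}
\end{proof}

\section{Polynomial time in fixed dimension}\label{sec:fixed}

For fixed $d$ the bound of Theorem~\ref{thm:quasi} is still superpolynomial. We
now recurse on the dimension instead of the scale.

\begin{thm}[fixed dimension]\label{thm:fixed}
$\Min$ is solvable deterministically with $(R+1)(n+d)^{\bigO(d)}$ operations,
and with $\bigO((R+1)n^{d+2})$ operations if $d$ is fixed. The oracle is only
asked for precision $2^{-\bigO(n+d)}$.
\end{thm}

In Euclidean space one can minimize over a hyperplane and let the gradient at
the minimizer select a side. Here the restriction to a hyperplane of a chart is
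not convex, and we cannot expect to minimize it. However, the failure of
convexity is small \emph{relative to the gradient}. It matters only when the
gradient is almost normal to the hyperplane, and then the side can already be
selected. The following Euclidean statement makes this precise. In this section
$\|\cdot\|$ is the maximum norm and $\|\cdot\|_1$ its dual.

\begin{lem}[bisection with tilted gradients]\label{lem:bisect}
Let $\alpha=35^{-d}/8$, $0<\rho\le1/4$ and $0<\sigma\le1\le\Lambda$. Let $\Phi$
be continuous on $Q=[-2\rho,2\rho]^d$ and attain its minimum in
$[-\rho,\rho]^d$. Suppose that a routine, called at $y\in Q$, either reports
\emph{success} or returns $G\in\IR^d$ with $\|G\|_1\ge\sigma$ and
\begin{equation}\label{eq:tilt}
  -\alpha\|G\|_1\|z-y\|\le\Phi(z)-\Phi(y)-\ip{G}{z-y}
  \le\alpha\|G\|_1\|z-y\|+\Lambda\|z-y\|^2
\end{equation}
for all $z\in Q$. Then success can be forced within
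$\bigl(\bigO(d\log(\Lambda/(\alpha\sigma)))\bigr)^d$ calls, with $\bigO(d^2)$
further operations per call.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Choose $\rho=2^{-\Theta(d)}$ such that $r=2\rho\sqrt d$ satisfies $r\le1/4$ and
$C_1r^2\sqrt d\le\alpha/2$. By Lemma~\ref{lem:small} it suffices to find
$\delta$-minimizers of $F_0$ on balls $B=\ball(c,\rho)$, where
$\delta=2^{-\Theta(n+d)}$. Put $F=F_0^B$. This function is $4$-Lipschitz and
attains its global minimum $F^*$ in $B$. If $F(q)\le F^*+\delta$, then $\pi_Bq$
is a point of the required kind.

Let $\sigma=\delta/2$. Let $h$ be the envelope of $F$ for a parameter
$\lambda=2^{-\Theta(n+d)}$ with $2^{16}\lambda\sqrt d\le\alpha\sigma$. Put
$\Phi=h\circ\exp_c$ on $Q$ and $\Lambda=2d/\lambda$. By Lemma~\ref{lem:env}(2),
$\Phi$ attains its minimum $F^*$ in $[-\rho,\rho]^d$. Note that
$\exp_cQ\subseteq\ball(c,r)$.

\emph{The routine.} Let $\hat y\in Q$. The minimizer $q_y$ of $H_y$ lies in
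$\ball(y,4\lambda)$, and $H_y$ is $8$-Lipschitz on this ball.
Lemmas~\ref{lem:ell} and~\ref{lem:base} find a $(2^{16}\lambda^3)$-minimizer $q$
of $H_y$ there, using $\bigO(d^2\log(1/\lambda))$ oracle calls. By
Lemma~\ref{lem:env}(1) we have $\dist(q,q_y)\le2^9\lambda^2$. So
$g=-\lambda^{-1}\log_yq$ satisfies $|g-g_y|\le2^9\lambda\le\sigma$.

If $|g|\le\sigma$, report success and output $\pi_Bq$. Otherwise return
$G=\Gamma_{\hat y}^{-1}g$.

\emph{Correctness:} In case of success $|g_y|\le2\sigma$. A minimizer of $h$
lies within distance $1/2$ of $y$, so $h(y)\le F^*+\sigma$. Hence
$F(q)\le H_y(q)\le F^*+\delta$.

In the other case $\|G\|_1\ge|g|>\sigma$. For $\hat z\in Q$,
Fact~\ref{fact:comp}(2) and (4) give
\begin{align*}
  \bigl|\ip{g_y}{\log_yz}-\ip{G}{\hat z-\hat y}\bigr|
  &\le\bigl(2^{10}\lambda+C_1r^2|g|\bigr)\,|\hat z-\hat y|\\
  &\le\alpha\|G\|_1\|\hat z-\hat y\| .
\end{align*}
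Moreover $\dist(y,z)^2\le2d\,\|\hat z-\hat y\|^2$. So Lemma~\ref{lem:env}(3)
implies \eqref{eq:tilt}, and Lemma~\ref{lem:bisect} applies.

\emph{Complexity:} Lemma~\ref{lem:small} needs $2^{\bigO(d)}(R+1)n$ rounds.
Each calls the routine $(\bigO(d(n+d)))^d$ times, and one call takes
$\bigO(d^4(n+d))$ operations.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bisect}]
Put $\alpha_k=35^k\alpha$, $t=\alpha\sigma/\Lambda$ and $\tau=\alpha t/2$. We
define a recursive procedure. Its input is an axis-parallel box $A\subseteq Q$
with at most $k$ sides of positive length, the longest having length $w\le1$.
Unless success occurs, it returns a point $y\in A$ together with the answer $G$
of the routine at $y$, such that
\begin{equation}\label{eq:vi}
  \ip{G}{z-y}\ge-\alpha_kw\|G\|_1\qquad\text{for all }z\in A .
\end{equation}

If $A$ is a point, call the routine there. Otherwise fix, for the analysis only,
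a minimizer $p$ of $\Phi$ on $A$. We maintain a box $A'\subseteq A$ containing
$p$, initially $A'=A$. Let $w'$ be the length of its longest side, say in
coordinate $i$. Repeat the following.
\begin{enumerate}
\item If $w'\le\tau w$, call the routine at any $y\in A'$ and return $(y,G)$.
\item Let $A''$ consist of the points of $A$ within distance $w'$ of $A'$ in
  the maximum norm. Let $S\subseteq A''$ be the slice on which coordinate $i$
  equals the midpoint of the $i$-th side of $A'$. Apply the procedure to $S$
  with $k-1$, obtaining $(y,G)$.
\item If $|G_i|<20\alpha_{k-1}\|G\|_1$, return $(y,G)$. Otherwise replace $A'$
  by its intersection with $\{z\mid\sgn(G_i)(z_i-y_i)\le w'/4\}$.
\end{enumerate}

\emph{Correctness:} Consider first a return in step 1. Let $z\in A$ and
$z_t=y+t(z-y)$. The lower bound in \eqref{eq:tilt} gives
\[
  \Phi(z_t)\ge\Phi(p)\ge\Phi(y)-2w'\|G\|_1\ge\Phi(y)-t\alpha w\|G\|_1 .
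\]
Since $\Lambda tw\le\alpha\|G\|_1$, the upper bound gives
$\Phi(z_t)\le\Phi(y)+t\ip{G}{z-y}+2t\alpha w\|G\|_1$. So
$\ip{G}{z-y}\ge-3\alpha w\|G\|_1$, which implies \eqref{eq:vi}.

Now consider step 3 and write $a=\alpha_{k-1}\ge\alpha$. The sides of $S$ have
length at most $3w'$. By induction,
\begin{equation}\label{eq:slice}
  \sum_{j\ne i}G_j(z_j-y_j)\ge-3aw'\|G\|_1\qquad\text{for all }z\in A''.
\end{equation}
Since $\Phi(p)\le\Phi(y)$ and $\|p-y\|\le2w'$, the lower bound in
\eqref{eq:tilt} yields
\begin{equation}\label{eq:p}
  \ip{G}{p-y}\le2aw'\|G\|_1 .
\end{equation}
Together these give $G_i(p_i-y_i)\le5aw'\|G\|_1$. So if $|G_i|\ge20a\|G\|_1$,
the new box still contains $p$.

If instead $|G_i|<20a\|G\|_1$, then \eqref{eq:slice} and $|z_i-y_i|\le3w'/2$
show that $\ip{G}{z-y}\ge-33aw'\|G\|_1$ on $A''$. For arbitrary $z\in A$ the
point $z'=p+(w'/w)(z-p)$ lies in $A''$. Using \eqref{eq:p} we obtain
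\[
  \ip{G}{z-y}=\frac{w}{w'}\ip{G}{z'-y}-\Bigl(\frac{w}{w'}-1\Bigr)\ip{G}{p-y}
  \ge-35aw\|G\|_1 .
\]
This is \eqref{eq:vi}.

Finally run the procedure on $Q$ with $k=d$, and suppose it returns $(y,G)$.
Let $p\in[-\rho,\rho]^d$ minimize $\Phi$. Then
$\ip{G}{p-y}\le3\rho\alpha\|G\|_1$ by \eqref{eq:tilt}. The point $z$ with
$z_j=p_j-\rho\sgn(G_j)$ lies in $Q$, so \eqref{eq:vi} gives
$3\rho\alpha-\rho\ge-4\rho\alpha_d$. This is false, as $\alpha\le\alpha_d=1/8$.
Hence the run ends with success.

\emph{Complexity:} Each repetition that does not return shortens a longest side
of $A'$ by the factor $3/4$. So there are $\bigO(k\log(1/\tau))$ repetitions,
and the recursion has depth $d$.
\end{proof}

\section{Comparing oracles}\label{sec:values}

In Euclidean space, subgradients are dispensable. The same is true here.

\begin{thm}[values suffice]\label{thm:values}
If $f$ is given by a value oracle only, then the bounds on the number of
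operations in Theorems~\ref{thm:quasi} and~\ref{thm:fixed} hold up to a factor
$\poly(d,n)$. The oracle is only asked for precision $2^{-\poly(d,n)}$.
\end{thm}

We apply the Euclidean theory at a scale so small that it cannot detect the
curvature. Call a point \emph{$\gamma$-deep} in a set if the set contains the
$\gamma$-ball around it. A \emph{weak membership oracle}, given a point and
$\gamma>0$, correctly asserts either that the point is within $\gamma$ of the
set, or that it is not $\gamma$-deep.

\begin{fact}[{\cite[Cor.~4.3.12]{GLS88}}]\label{fact:gls}
Let a convex body be given by a weak membership oracle, an inner ball and an
outer radius. Given a linear objective and $\beta>0$ smaller than the inner
radius, one can find in oracle-polynomial time a point within $\beta$ of the
body whose objective value exceeds that of every $\beta$-deep point by at most
$\beta$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:values}]
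Let $\eta=2^{-\bigO(n+d)}$ be the finest precision needed to solve $\Min$ with
error $\varepsilon/2$; we may assume $\eta\le\varepsilon$. Let $h$ be the
envelope of $f$ for a parameter $\lambda\le\eta$ fixed below. As
$f-\lambda/2\le h\le f$, it suffices to minimize $h$, and values of $f$ serve as
values of $h$. It remains to approximate $g_y$ within $\eta$.

On the unit ball of $T_yM$ define
\[
  \psi(v)=\frac{f(\exp_y\lambda v)-f(y)}{\lambda}+\frac{|v|^2}{2}.
\]
Then $-1\le\psi\le3/2$, and the minimizer of $\psi$ is $v^*=-g_y$. By
Lemma~\ref{lem:env}(1) and Fact~\ref{fact:comp}(2),
\begin{equation}\label{eq:growth}
  \psi(v)\ge\psi(v^*)+|v-v^*|^2/2 .
\end{equation}

Let $u,v$ be in the unit ball and $m=\exp_y(\lambda((1-s)u+sv))$. By
Fact~\ref{fact:comp}(1) and (2), the squared distance from $m$ to the point at
fraction $s$ between $\exp_y\lambda u$ and $\exp_y\lambda v$ is at most
$2\lambda^4$. Hence
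\[
  \psi((1-s)u+sv)\le(1-s)\psi(u)+s\psi(v)+2\lambda .
\]
By Carath\'eodory's theorem, the largest convex minorant $\bar\psi$ of $\psi$
satisfies $\psi-2d\lambda\le\bar\psi\le\psi$.

Consider the convex body $K=\{(v,t)\mid|v|\le1,\ \bar\psi(v)\le t\le4\}$. It
lies between the balls of radii $1$ and $5$ around $(0,3)$. A weak membership
query with $\gamma\ge(2d+2)\lambda$ is answered by checking $|v|\le1$ and
$t\le4$, and comparing $t$ with a $\lambda$-approximation of $\psi(v)$.

Apply Fact~\ref{fact:gls} to minimize $t$ over $K$ with $\beta=\eta^2/100$. The
running time is $\poly(d,n)$, so all queries have $\gamma\ge2^{-\poly(d,n)}$,
with a polynomial independent of $K$. Choose $\lambda=2^{-\poly(d,n)}$ so small
that all of them can be answered and $2d\lambda\le\beta$.

The point $(1-\beta)(v^*,\psi(v^*))+\beta(0,3)$ is $\beta$-deep in $K$. So the
output $(v,t)$ has $t\le\psi(v^*)+5\beta$, and it is within $\beta$ of some
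$(v',t')\in K$. Then $\psi(v')\le\psi(v^*)+7\beta$. By \eqref{eq:growth},
$|v-v^*|\le\beta+\sqrt{14\beta}\le\eta$. Thus $-v$ is the required
approximation of $g_y$.
\end{proof}

\section{Future research}

The main question left open is whether the exponent $\bigO(\log n)$ in
Theorem~\ref{thm:quasi} can be made constant, as the problem of \cite{CMB23}
requires. Our recursion solves every smaller problem from scratch. Can
consecutive subproblems share their ellipsoids, at least on positive definite
matrices? In fixed dimension one may ask for $\bigO(n)$ operations in place of
$\bigO(n^{d+2})$. We have also not treated positive curvature, the bit cost of
the primitives of $M$, or constraint sets known only through weak membership.
The last would carry the reduction from membership to distance in
\cite[\S3.3]{Ros18} over to manifolds.

\end{document}
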